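\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcounter{mycount}
\newenvironment{letlist}{\begin{list}{\rm(\alph{mycount})}%
   {\usecounter{mycount}\labelwidth=1cm\itemsep 0pt}}{\end{list}}

\newcommand\s{\sigma}
\newcommand\ol{\overline}
\newcommand\oo{\infty}
\newcommand\De{\Delta}
\newcommand\de{\delta}
\newcommand\om{\omega}
\newcommand\ka{\kappa}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\RR{{\mathbb R}}
\newcommand\PP{{\mathbb P}}
\newcommand\sE{{\mathcal E}}
\newcommand\zc{z_{\mathrm c}}
\newcommand\Aut{\mathrm{Aut}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Self-avoiding walks above four dimensions]{Self-avoiding walks on transitive graphs\\ of dimension greater than four}
\author{Claude}
\date{Autonomous unpublished manuscript}

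\begin{abstract}
The number $\s_n$ of $n$-step self-avoiding walks from a vertex of a
vertex-transitive graph $G$ grows at an exponential rate $\mu$.
It is shown that $G$ satisfies the bubble condition, and that $\s_n$ has exact order $\mu^n$,
whenever $G$ has faster than quartic volume growth and either has large girth,
or is edge-transitive with large degree, or is sufficiently spread out.
Every infinite, finitely generated group outside five commensurability classes
has a Cayley graph with $\s_n\sim A\mu^n$.
The proof is a lace expansion in which an operator inequality takes the place of Fourier analysis.
\end{abstract}

\keywords{Self-avoiding walk, connective constant, bubble condition, lace expansion,
vertex-transitive graph, Cayley graph}
\subjclass[2020]{05C30, 82B41, 60K35}
\maketitle

\section{Introduction}\label{sec:intro}

Let $\s_n$ be the number of $n$-step self-avoiding walks (SAWs) from a given vertex of an
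infinite, vertex-transitive graph $G$. Hammersley \cite{jmh} showed that $\s_n^{1/n}$ has a limit
$\mu$, the \emph{connective constant}. Grimmett and Li \cite{GL} proved that
$\sqrt{\De-1}\le\mu\le\De-1$ for simple graphs of degree $\De$, and they interpreted this as
a bound on the position of the singularity of the generating function $\sum_n\s_nz^n$.
This paper is about the nature of that singularity. It is expected to have the order of a simple pole
as soon as the dimension of $G$ exceeds four, whatever the algebraic structure of $G$.

Let $v(r)$ be the volume of a ball of radius $r$. We say that $G$ has \emph{dimension greater than
four} if $\limsup_{r\to\oo} v(r)/r^4=\oo$. The \emph{spread-out graph} $G^{(r)}$ is obtained by joining
every two distinct vertices of $G$ at distance $r$ or less. Here is our main result.

\begin{theorem}\label{thm:0}
There is an absolute constant $C_0$ with the following property. Let $G$ be an infinite,
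connected, locally finite, vertex-transitive, simple graph of dimension greater than four.
Suppose that
\begin{letlist}
\item $G$ has girth at least $C_0$, or
\item $G$ is edge-transitive with degree at least $C_0$, or
\item $G=G_0^{(r)}$, where $G_0$ is vertex-transitive with degree $\De_0$, and $r\ge C_0\De_0^2$.
\end{letlist}
Then $G$ satisfies the bubble condition, and $\s_n\asymp\mu^n$. If $G$ is unimodular, and in
particular if it is amenable or a Cayley graph, then $\s_n\sim A\mu^n$ for some $A\in[1,\oo)$.
\end{theorem}

By Gromov's theorem \cite{Gro}, the infinite, finitely generated groups of at most quartic growth are those
commensurable with $\ZZ$, $\ZZ^2$, $\ZZ^3$, $\ZZ^4$, or the discrete Heisenberg group.
For every other such group, therefore, $\s_n\sim A\mu^n$ on all sufficiently spread-out Cayley graphs.
In the unimodular case we obtain also an infrared bound, the existence of the infinite SAW,
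and, when the growth is polynomial, the diffusive scale $\sqrt n$.

Earlier results of this kind fall into two families. The first concerns $\ZZ^d$, and is based on the lace
expansion of Brydges and Spencer \cite{BS}. It includes the theorem of Hara and Slade \cite{HS} for
$d\ge5$, and the earlier results for large $d$ and for spread-out lattices (see \cite[Chap.\ 6]{ms}).
Convergence of the expansion is proved with the Fourier transform \cite{Sl}, or with
sharp estimates for Green functions on $\ZZ^d$ \cite{BHK}. The recent alternative approach of \cite{DMPS}
is also set in $\ZZ^d$. The second family concerns non-amenable graphs. It includes certain hyperbolic tilings
\cite{MW}, graphs whose girth is large in terms of their spectral radius \cite{NP},
and all non-unimodular graphs \cite{Hut}.

The amenable graphs with a non-commutative structure lie between these families, and they are the main
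subject of Theorem \ref{thm:0}. We know of no earlier proof of the bubble condition for a Cayley graph
of a torsion-free, non-abelian nilpotent group, or of a group of intermediate growth. (See \cite{Grig} for
bounds on $\mu$ for Grigorchuk groups.) Each of (a)--(c) serves to provide a small parameter, and we do not
settle the case of an arbitrary graph of dimension greater than four.

The new ingredient is Theorem \ref{thm:key}, a pointwise bound for a positive operator in terms of its inverse.
It is proved in Section \ref{sec:basic}, after the notation of Section \ref{sec:notation}.
Section \ref{sec:mf} contains a fuller form of Theorem \ref{thm:0}, together with the random-walk criterion
from which it is derived. The proofs of these results occupy Section \ref{sec:pf}.

\section{Notation}\label{sec:notation}

Throughout, $G=(V,E)$ is infinite, connected, simple, and vertex-transitive, with degree
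$3\le\De<\oo$, graph-distance $d_G$, and a fixed root $o$. For real $r\ge0$, the ball of radius
$r$ about $o$ is $B(r)$, and $v(r)=|B(r)|$. We quote two facts about growth. If $v$ is bounded by a
polynomial, then $v(r)\asymp r^d$ for some integer $d$; see \cite{Gro,Tro}. Secondly, by a theorem of
Tessera and Tointon \cite{TT}, there is an absolute constant $c>0$ such that every $G$ of dimension
greater than four satisfies
\begin{equation}\label{growth}
v(r)\ge cr^5,\qquad r\ge 0.
\end{equation}
The uniformity of $c$ is needed only to make $C_0$ absolute.

A walk is written $\om=(\om_0,\dots,\om_n)$, and $|\om|=n$ is its length. It \emph{backtracks} at time $t$ if
$\om_{t-1}=\om_{t+1}$. Let $\s_n(x,y)$ be the number of $n$-step SAWs from $x$ to $y$, and let $\PP_n$
be the uniform measure on $n$-step SAWs from $o$. Set
$$
T_z(x,y)=\sum_{n\ge0}\s_n(x,y)z^n,\qquad \chi(z)=\sum_{n\ge0}\s_nz^n,\qquad \zc=1/\mu.
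$$
By submultiplicativity, $\s_n\ge\mu^n$, so that $\chi(z)\to\oo$ as $z\uparrow\zc$.
The \emph{bubble condition} states that $\sum_yT_{\zc}(o,y)^2<\oo$.

A \emph{kernel} is a function $F:V\times V\to\RR$ with $F(\alpha x,\alpha y)=F(x,y)$ for all
$\alpha\in\Aut(G)$. We write $\|F\|_p$ for the $\ell^p$ norm of $F(o,\cdot)$, and
$$
\ol F=\sum_yF(o,y),\qquad \tr F=F(o,o).
$$
The matrix product of two kernels is $FF'$, and their pointwise product is $F\circ F'$.
By Minkowski's inequality, $\|FF'\|_p\le\|F\|_1\|F'\|_p$. Bounded operators on the real space
$\ell^2(V)$ that commute with $\Aut(G)$ are identified with their kernels, and $F\preceq F'$ means that
$F'-F$ is positive semi-definite.

The graph is \emph{unimodular} if $\sum_yF(o,y)=\sum_yF(y,o)$ for all kernels $F\ge0$, or equivalently
if the Haar measure of $\Aut(G)$ is both left- and right-invariant. Cayley graphs and amenable graphs
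are unimodular; see \cite[Chap.\ 8]{LP}. On a unimodular graph, transposition preserves $\|F\|_p$, the
operator norm of $F$ is at most $\|F\|_1$, and $\tr(FF')=\tr(F'F)$ for bounded operators. Furthermore,
if a non-negative invariant function of $(x_0,\dots,x_k)$ is summed subject to $x_i=o$, the result does not depend
on $i$. We refer to a change of $i$ as \emph{re-rooting}.

Let $P$ be the transition kernel of simple random walk, and $L=I-P$. The spectral measure
$\nu$ is the probability measure on $[0,2]$ with $\tr h(L)=\int h\,d\nu$ for bounded measurable $h$. Thus
$$
q_n=\int(1-s/2)^n\,\nu(ds)
$$
is the $n$-step return probability of the lazy random walk.

\section{Basic facts for kernels}\label{sec:basic}

In this section, $G$ is unimodular. We begin with a substitute for the function
$1-\cos(k\cdot x)$ on $\ZZ^d$.

Normalize the Haar measure on $\Aut(G)$ so that $\{\alpha:\alpha x=y\}$ has mass $1$ for all $x,y\in V$.
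Given a unit vector $f\in\ell^2(V)$, define unit vectors $e_x\in L^2(\Aut(G))$ by $e_x(\alpha)=f(\alpha x)$, and let
\begin{equation}\label{psi}
\psi(x,y)=1-\langle e_x,e_y\rangle=\tfrac12\|e_x-e_y\|^2.
\end{equation}
Then $\psi$ is a symmetric kernel with values in $[0,2]$ that vanishes on the diagonal, and
\begin{equation}\label{tri}
\psi(x_0,x_k)\le k\sum_{i=1}^k\psi(x_{i-1},x_i).
\end{equation}
If $\|F\|_1<\oo$, we have
$\sum_yF(o,y)\langle e_o,e_y\rangle=\int f(\alpha o)(Ff)(\alpha o)\,d\alpha=\langle f,Ff\rangle$. That is,
\begin{equation}\label{form}
\ol{F\circ\psi}=\ol F-\langle f,Ff\rangle .
\end{equation}

\begin{theorem}\label{thm:key}
Let $T$ and $M$ be symmetric kernels with finite $1$-norms such that $TM=I$ and $T\succeq0$.
For every $\psi$ of the form \eqref{psi},
$$
\|T\circ\psi\|_\oo\le2\,\|T\|_2^2\,\|M\circ\psi\|_1 .
$$
\end{theorem}

This does the work of the trigonometric lemma of \cite{BCHSS} (see also \cite[Chap.\ 5]{Sl}).
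The first step of its proof is a standard argument for the operator Jensen inequality;
compare \cite{Choi}.

\begin{proof}
Let $W$ be the isometry from $\ell^2(V)$ into $\ell^2(V)\otimes L^2(\Aut(G))$ given by
$(Wu)(x)=u(x)e_x$. A kernel $F$ acts on the first factor of the larger space, and
$W^*FW=F-F\circ\psi$. For vectors $a$, $h$ in that space, the inequality
$\langle a-Mh,T(a-Mh)\rangle\ge0$ reads
$$
\langle a,Ta\rangle\ge2\langle a,h\rangle-\langle h,Mh\rangle .
$$
Take $a=Wu$ and $h=WTu$, where $u\in\ell^2(V)$. We obtain
$$
\langle u,Tu\rangle-\langle u,(T\circ\psi)u\rangle
\ge\langle u,Tu\rangle+\langle Tu,(M\circ\psi)Tu\rangle .
$$
With $\lambda=\|M\circ\psi\|_1$, this gives $\langle u,(T\circ\psi)u\rangle\le\lambda\|Tu\|^2$.
Therefore, $N=\lambda T^2-T\circ\psi$ is positive semi-definite. Since $\psi(x,x)=0$,
every diagonal entry of $N$ equals $\lambda\|T\|_2^2$, and hence
$|N(x,y)|\le\lambda\|T\|_2^2$ for all $x$, $y$. Also $|T^2(x,y)|\le\|T\|_2^2$ by the
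Cauchy--Schwarz inequality, and the claim follows.
\end{proof}

Three further lemmas will be needed. We write $X_+$ for the positive part of a self-adjoint operator $X$.

\begin{lemma}\label{lem:trace}
If $X\preceq Y$ are kernels of bounded self-adjoint operators, then $\|X_+\|_2\le\|Y_+\|_2$.
\end{lemma}

\begin{proof}
For $F,F'\succeq0$, we have $\tr(FF')=\tr(F^{1/2}F'F^{1/2})\ge0$. Since $X\preceq Y_+$,
$$
\|X_+\|_2^2=\tr(X_+X)\le\tr(X_+Y_+)\le\|X_+\|_2\|Y_+\|_2,
$$
as required.
\end{proof}

\begin{lemma}\label{lem:diag}
Let $N\ge2$, and let $F_1,\dots,F_{2N-1}$ be non-negative kernels. With the conventions
$u_0=u_1=o$ and $u_{N+1}=u_N$, we have for every $j$ that
$$
\sum_{u_2,\dots,u_N}\ \prod_{i=1}^NF_{2i-1}(u_{i-1},u_{i+1})\prod_{i=1}^{N-1}F_{2i}(u_{i+1},u_i)
\le\|F_j\|_\oo\prod_{l\ne j}\|F_l\|_2 .
$$
\end{lemma}

\begin{proof}
For $N=2$, this is the Cauchy--Schwarz inequality. Let $N\ge3$. By reversing the order of the $u_i$,
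transposing the kernels, and re-rooting, we may assume that $j\ge N$. Re-root at $u_2$, and sum over $u_1$.
The three factors containing $u_1$ are replaced by
$$
F'(u_2,u_3)=\sum_{u_1}F_1(u_1,u_2)F_2(u_2,u_1)F_3(u_1,u_3),
$$
and $\|F'\|_p\le\|F_1\|_2\|F_2\|_2\|F_3\|_p$ for $p=2,\oo$. What remains is the sum of order $N-1$ with
kernels $F',F_4,\dots,F_{2N-1}$, and we conclude by induction.
\end{proof}

The last lemma is proved by the spectral embedding method of Lyons and Oveis Gharan \cite{LO}.

\begin{lemma}\label{lem:spec}
Suppose that
\begin{letlist}
\item $G_0=G$ and $\theta=\De$, or
\item $G_0=G$ is edge-transitive and $\theta=1$, or
\item $G=G_0^{(r)}$, where $G_0$ is vertex-transitive with degree $\De_0$, and $\theta=4\De_0$.
\end{letlist}
Let $v_0$ be the volume function of $G_0$. For $s>0$,
$$
\nu[0,s]\le4\big/v_0\bigl((2\theta s)^{-1/2}\bigr).
$$
\end{lemma}

\begin{proof}
Let $Q$ be the spectral projection of $L$ for $[0,s]$, let $q=\tr Q=\nu[0,s]$, and let
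$D(x,y)=\|Q(x,\cdot)-Q(y,\cdot)\|^2=2q-2Q(x,y)$. Then
$$
\sum_{y\sim x}D(x,y)=2\De\tr(LQ)\le2\De sq .
$$
We claim that $D(x,y)\le2\theta sq$ for every edge $\langle x,y\rangle$ of $G_0$. This is immediate in cases
(a) and (b). In case (c), sum the inequality $D(x,y)\le2D(x,u)+2D(u,y)$ over all $u$ within
$G_0$-distance $r-1$ of $x$. This gives $v_0(r-1)D(x,y)\le8\De sq$, and the claim holds since
$\De=v_0(r)-1\le\De_0v_0(r-1)$.

By the triangle inequality for $\sqrt D$, every $y$ within $G_0$-distance $\rho=(2\theta s)^{-1/2}$ of $o$
has $D(o,y)\le q$, and hence $Q(o,y)\ge q/2$. Therefore, $q=\sum_yQ(o,y)^2\ge v_0(\rho)q^2/4$.
\end{proof}

\section{Mean-field behaviour of transitive graphs}\label{sec:mf}

We call $G$ \emph{mean-field} if it has the following four properties.
\begin{enumerate}
\item[(M1)] $\|T_{\zc}\|_2\le3$. In particular, the bubble condition holds.
\item[(M2)] The limit $A=\lim_{n\to\oo}\s_n\mu^{-n}$ exists in $[1,\oo)$.
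\item[(M3)] For $0\le z<\zc$, the operator $T_z$ is invertible, and
$$
\tfrac15\bigl(\chi(z)^{-1}I+L\bigr)\preceq T_z^{-1}\preceq\chi(z)^{-1}I+5L .
$$
\item[(M4)] For every $k$, the law under $\PP_n$ of the first $k$ steps converges as $n\to\oo$.
\end{enumerate}
On $\ZZ^d$, (M3) is the two-sided infrared bound. The limits in (M4) define a probability measure on infinite
SAWs, as was found by Lawler \cite{Law} for $\ZZ^d$ with large $d$.

Hutchcroft \cite{Hut} proved that every non-unimodular transitive graph satisfies the bubble condition and
has $\s_n\asymp\mu^n$. Theorem \ref{thm:0} is therefore a consequence of the next theorem.

\begin{theorem}\label{thm:1}
There is an absolute constant $C_0$ such that every unimodular graph of dimension greater than four that
satisfies one of conditions {\rm(a)--(c)} of Theorem \ref{thm:0} is mean-field.
\end{theorem}

Here are some examples. Condition (a) holds for the free nilpotent groups of rank two and large class, with their
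standard generators. Condition (b) holds for $\ZZ^d$ with large $d$, and for the Heisenberg groups
$H_{2k+1}(\ZZ)$ with large $k$ and their $4k$ standard generators. Condition (c) applies with $G_0$ any Cayley graph of
the Grigorchuk group.

Four is the predicted upper critical dimension. On $\ZZ^4$, logarithmic corrections to (M2) are expected even for
spread-out graphs, and they have been proved in \cite{BBS} for the susceptibility of a weakly self-avoiding walk.
We ask whether (M2) and the bubble condition hold in dimension greater than four without any of (a)--(c),
and whether Theorem \ref{thm:key} leads similarly to the triangle condition for percolation in dimension greater than six.

When the growth is polynomial, the walk lives on the diffusive scale.

\begin{theorem}\label{thm:2}
Let $G$ be as in Theorem \ref{thm:1}, and suppose it has polynomial growth. Let $\om$ have law $\PP_n$, and let $k$ be
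independent of $\om$ and uniform on $\{1,\dots,n\}$. There exists $C=C(G)$ such that, for all $n,\lambda\ge1$,
$$
\PP\bigl(\lambda^{-1}\sqrt n<d_G(o,\om_k)<\lambda\sqrt n\bigr)\ge1-C\lambda^{-2}.
$$
\end{theorem}

Theorem \ref{thm:1} will be derived from a criterion that involves only the girth and the random walk.
Let $g\ge3$ be an integer such that $G$ has no cycle of length less than $g$; the value $g=3$ is always
allowed. Put
\begin{equation}\label{beta}
m=\lceil g/6\rceil,\qquad\de=(\De-1)^{-m},\qquad\beta=\sum_{n\ge1}n\min\{q_n,\de\}.
\end{equation}

\begin{theorem}\label{thm:3}
There are absolute constants $\beta_0>0$ and $C<\oo$ such that every unimodular graph with $\beta\le\beta_0$
is mean-field, and satisfies
$$
(\De-1)\bigl(1-C\sqrt\beta/g\bigr)\le\mu\le\De-1 .
$$
\end{theorem}

\section{Proofs of Theorems \ref{thm:1}--\ref{thm:3}}\label{sec:pf}

Let $G$ be unimodular, with $g$, $m$, $\de$, $\beta$ as in \eqref{beta}. Note that
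\begin{equation}\label{mg}
2m<g,\qquad m\le 2m-1\le\lceil g/3\rceil .
\end{equation}
Except in the proof of Theorem \ref{thm:2}, $C$ denotes an absolute constant whose value may change from line to line.
Sums over walks $\om$ are over walks from $o$ unless stated otherwise.

\subsection*{The expansion}
We use the lace expansion of \cite{BS}, with backtracking treated separately in the spirit of \cite{FH}.
Let $\om$ be a walk of length $n\ge1$. For $0\le s<t\le n$, let $U_{st}=-1$ if $t-s\ge3$ and $\om_s=\om_t$, and
$U_{st}=0$ otherwise. A set $\Lambda$ of pairs $st$ is \emph{connected} if the open intervals $(s,t)$ cover $(0,n)$.
Define $\iota(\om)=1$ if $n=1$, and
$$
\iota(\om)=1(\om\text{ does not backtrack})\sum_{\Lambda\text{ connected}}\ \prod_{st\in\Lambda}U_{st},\qquad n\ge2 .
$$

The walk $\om$ is a SAW if and only if it does not backtrack and $\prod_{s<t}(1+U_{st})=1$. Expand this product as a sum over
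sets $\Lambda$, and cut $\om$ at the times that lie in no interval $(s,t)$ of $\Lambda$. This yields
$$
1(\om\text{ is a SAW})=\sum_{\om=\om^1\cdots\om^k}\ \prod_{i=1}^k\iota(\om^i)\prod_{i=1}^{k-1}(1-b_i).
$$
The sum is over all decompositions of $\om$ into consecutive subwalks of positive length, and $b_i$ is the indicator
that $\om$ backtracks at the junction of $\om^i$ and $\om^{i+1}$. On expanding the last product, we find that
\begin{equation}\label{exp}
1(\om\text{ is a SAW})=\sum_{\om=\om^1\cdots\om^k}\ \prod_{i=1}^k\ka(\om^i),
\end{equation}
where
\begin{equation}\label{kappa}
\ka(\om)=\sum_{\om=\om^1\cdots\om^k}\ \prod_{i=1}^k\iota(\om^i)\prod_{i=1}^{k-1}(-b_i).
\end{equation}

Write $\ka=\ka_0+\ka_1$, where $\ka_0$ is the term of \eqref{kappa} in which every $\om^i$ is a single step.
These functions are invariant under automorphisms and under reversal of the walk.
Let $K(x,y)$ be the sum of $z^{|\om|}\ka(\om)$ over walks from $x$ to $y$, and define $K_0$, $K_1$ likewise.
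We have $\ka_0(\om)=(-1)^{|\om|-1}$ if $\om$ oscillates on a single edge, and $\ka_0(\om)=0$ otherwise. Thus, for $z<1$,
\begin{equation}\label{K0}
K_0=\frac{z\De}{1-z^2}(P-zI),\qquad 1-\ol{K_0}=\frac{1-(\De-1)z}{1+z}.
\end{equation}

Let $0\le z<\zc$, write $T=T_z$, and set
$$
H(x,y)=\sum_{n\ge m}\s_n(x,y)z^n,\qquad\eta=\eta(z)=\|H\|_2 .
$$
We shall work under the hypothesis
\begin{equation}\label{hyp}
(\De-1)z\le1+\frac1{4g},\qquad\eta(z)\le\eta_0,
\end{equation}
where $\eta_0<1$ is the constant of the next lemma. This implies that $z\le\frac{13}{24}$, $z\De\le\frac{13}8$, and
$(\De-1)z^2\le\frac35$. By \eqref{mg}, distinct SAWs from $o$ of length at most $m$ have distinct endpoints, whence
$\|T-H\|_2^2\le1+\frac32\sum_{n\ge1}(\frac35)^n<4$. Therefore,
\begin{equation}\label{three}
\|T\|_\oo\le\|T\|_2\le3 .
\end{equation}
Given a unit vector $f$ with associated kernel $\psi$, we have by \eqref{form} that
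$$
\sE:=z\sum_{y\sim o}\psi(o,y)=z\De\langle f,Lf\rangle .
$$

\begin{lemma}\label{lem:lace}
There are absolute constants $\eta_0\in(0,1)$ and $C_1$, with $C_1\eta_0\le\frac1{100}$, such that \eqref{hyp} implies
\begin{gather}
\sum_\om|\om|\,z^{|\om|}|\ka_1(\om)|\le C_1\eta,\label{b1}\\
\|K_1\circ\psi\|_1\le C_1\eta\bigl(\sE+\|T\circ\psi\|_\oo\bigr)\quad\text{for every unit vector $f$}.\label{b2}
\end{gather}
\end{lemma}

\begin{proof}
For a walk of length $n$, let
$\Psi(\om)=\psi(\om_0,\om_1)+\psi(\om_0,\om_n)+\psi(\om_{n-1},\om_n)$.
We show first that, if $\eta\le10^{-4}$,
\begin{gather}
\sum_{|\om|\ge2}|\om|\,z^{|\om|}|\iota(\om)|\le C\eta,\label{i1}\\
\sum_{|\om|\ge2}\Psi(\om)z^{|\om|}|\iota(\om)|\le C\eta\bigl(\sE+\|T\circ\psi\|_\oo\bigr).\label{i2}
\end{gather}

A \emph{lace} on $[0,n]$ is either the single pair $0n$, or a set of $N\ge2$ pairs $s_it_i$ with
$$
0=s_1<s_2<t_1\le s_3<t_2\le\dots\le s_N<t_{N-1}<t_N=n .
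$$
These times divide $[0,n]$ into $2N-1$ intervals, and $\om$ into $2N-1$ \emph{segments}, numbered in order.
The resummation identity of \cite{BS} (see \cite[Sect.\ 3.3]{Sl}), valid for arbitrary numbers $U_{st}$, is
$$
\sum_{\Lambda\text{ connected}}\ \prod_{st\in\Lambda}U_{st}
=\sum_{\Lambda\text{ a lace}}\ \prod_{st\in\Lambda}U_{st}\prod_{st\in\mathcal C(\Lambda)}(1+U_{st}).
$$
Here, $\mathcal C(\Lambda)$ is a set of pairs that contains every pair outside $\Lambda$ whose two members lie in
the same one of the $2N-1$ intervals. It follows that $|\iota(\om)|$ is at most the number of laces for which
$\om$ does not backtrack, $\om_{s_i}=\om_{t_i}$ for all $i$, and in addition $\om$ is a cycle (if $N=1$) or every
segment is a SAW (if $N\ge2$).

Consider $N=1$. A cycle of length $n\ge g$ may be cut at any of the $n-m\ge n/2$ times in $[m,n-1]$, giving a SAW of length
at least $m$ followed by a SAW. The contribution to \eqref{i1} is thus at most $2(HT)(o,o)\le6\eta$.
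By removing the first or the last edge of the cycle, we bound the contribution to \eqref{i2} by
$2\sE\|H\|_\oo\le2\sE\eta$.

Now let $N\ge2$ and $u_i=\om_{s_i}$. The endpoints of the $l$th segment are the arguments of $F_l$ in Lemma \ref{lem:diag}.
Call a segment \emph{long} if its length is at least $m$. The part of $\om$ between times $s_i$ and $t_i$,
called the $i$th \emph{loop}, consists of those of the segments $2i-2$, $2i-1$, $2i$ that exist. It is closed and does not
backtrack, so it contains a cycle. Each loop has therefore a segment of length at least $g/3$, which is long by \eqref{mg}.
An even segment lies in two loops, and an odd segment in only one.

We apply Lemma \ref{lem:diag} with one distinguished segment $j$, and with $F_l=H$ or $F_l=T$ for the other segments according as they
are long or not. On summing over the $2^{2N-2}$ possibilities, and using \eqref{three}, we see that the configurations in which at least $h$
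of the other segments are long contribute at most
\begin{equation}\label{diag}
\|F_j\|_\oo\,36^{N-1}\eta^h .
\end{equation}

For \eqref{i1}, let $j$ be a longest segment. Its length $n_j$ satisfies $|\om|\le(2N-1)n_j$ and $n_j\ge2m-1$.
It may be cut at any of the $n_j-m+1\ge n_j/2$ times in $[m,n_j]$, so that the factor $n_j$ is accounted for
by taking $F_j=2HT$. This kernel has $\|F_j\|_\oo\le6\eta$. At least $N-2$ loops do not contain segment $j$, so we may take $h=(N-2)/2$.
The total contribution is at most
$$
\sum_{N\ge2}(2N-1)^2\,6\eta\,36^{N-1}\eta^{(N-2)/2}\le C\eta .
$$

For \eqref{i2}, we distinguish only odd segments, so that we may take $h=\lceil(N-1)/2\rceil\ge1$.
The term $\psi(\om_0,\om_1)$ is absorbed into segment $1$, with
$$
F_1(x,y)=\sum_{w\sim x}z\psi(x,w)T(w,y)\le3\sE,
$$
and the term $\psi(\om_{n-1},\om_n)$ is absorbed similarly into segment $2N-1$.
The odd segments link $u_1$ to $u_3$, $u_3$ to $u_5$, and so on, and also $u_{N-1}$ to $u_N$.
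By \eqref{tri}, $\psi(\om_0,\om_n)=\psi(u_1,u_N)$ is at most $N$ times the sum, over the $N$ odd segments $j$, of the value of $\psi$ at
the endpoints of segment $j$. For these terms we take $F_j=T\circ\psi$. By \eqref{diag}, the total contribution is at most
$$
\sum_{N\ge2}\bigl(6\sE+N^2\|T\circ\psi\|_\oo\bigr)36^{N-1}\eta^{\lceil(N-1)/2\rceil},
$$
and \eqref{i2} follows.

It remains to pass from $\iota$ to $\ka_1$. Each non-zero term of $\ka_1(\om)$ arises from a decomposition
$$
\om=\rho^0\om^1\rho^1\cdots\om^k\rho^k,\qquad k\ge1,
$$
where the $\om^i$ are the pieces of length at least $2$, and each $\rho^i$ is a possibly empty run of single steps.
The walk backtracks at every junction. Hence $\rho^0$ oscillates on the first edge of $\om^1$, and $\rho^i$
oscillates on the last edge of $\om^i$ for $i\ge1$. In particular, each run is determined by its length and by that piece, and \eqref{tri} gives
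$$
\psi(\om_0,\om_{|\om|})\le(2k+1)\sum_{i=1}^k\Psi(\om^i).
$$
Re-root at the start of $\om^1$, and sum successively over the pieces and the lengths of the runs, discarding all other constraints.
Since $\sum_nz^n\le3$ and $\sum_nnz^n\le3$, we deduce from \eqref{i1}--\eqref{i2} that \eqref{b1} and \eqref{b2} hold with
$C_1\eta$ replaced by
$$
\sum_{k\ge1}k(2k+1)3^{k+1}(C\eta)^k .
$$
This is at most $C_1\eta$ for small $\eta$. Finally, we reduce $\eta_0$ until $C_1\eta_0\le\frac1{100}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Choose $\beta_0$ such that $50\sqrt{\beta_0}<\eta_0$. Let $\mathcal I$ be the set of $z\in[0,\zc)$ that satisfy \eqref{hyp}.
Since $\eta$ is continuous and increasing, with $\eta(0)=0$, this is an interval that contains $0$ and is closed in $[0,\zc)$.
We shall show that both inequalities in \eqref{hyp} are strict on $\mathcal I$, so that $\mathcal I=[0,\zc)$.

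\smallskip\noindent\emph{The infrared bound.}
Let $z\in\mathcal I$ and $\chi=\chi(z)$. By \eqref{b1}, the series defining $K$ converges absolutely in the $1$-norm.
Separating the first or the last factor in \eqref{exp} gives $T=I+KT=I+TK$. Hence,
\begin{equation}\label{inv}
T^{-1}=I-K,\qquad\chi^{-1}=1-\ol K .
\end{equation}
On $\mathcal I$, the self-adjoint operators $T_z$ are invertible and norm-continuous in $z$, and $T_0=I$.
The bottom of the spectrum therefore never reaches $0$, and $T\succeq0$.

Fix a unit vector $f$, and let $\xi=\|K_1\circ\psi\|_1$, which is finite since $\psi\le2$.
By \eqref{K0}, $K_0\circ\psi$ is non-negative with sum $\sE/(1-z^2)\in[\sE,2\sE]$.
By Theorem \ref{thm:key} with $M=I-K$, and \eqref{three},
$$
\|T\circ\psi\|_\oo\le18(2\sE+\xi).
$$
Substituting this into \eqref{b2}, we obtain $100\xi\le37\sE+18\xi$, whence $\xi\le\frac12\sE$.
By \eqref{form} and \eqref{inv}, $\langle f,T^{-1}f\rangle=\chi^{-1}+\ol{K\circ\psi}$, and the last term lies in
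$[\frac12\sE,\frac52\sE]$. Since $f$ was arbitrary,
$$
\chi^{-1}I+\tfrac12z\De L\preceq T^{-1}\preceq\chi^{-1}I+\tfrac52z\De L .
$$
The upper bound of (M3) follows, as does the lower bound when $z\De\ge\frac12$. If $z\De<\frac12$, then $\chi\le2$,
so that $L\preceq4\chi^{-1}I$, and the lower bound follows again. Thus the inequalities of (M3) hold on $\mathcal I$.

\smallskip\noindent\emph{Improvement of \eqref{hyp}.}
A walk with $\ka_1(\om)\ne0$ contains a cycle, so that $\|K_1\|_1\le C_1\eta/g$ by \eqref{b1}.
Since $\chi^{-1}>0$, we have by \eqref{K0} and \eqref{inv} that
\begin{equation}\label{imp1}
(\De-1)z\le1+(1+z)\|K_1\|_1\le1+\frac{2C_1\eta}g<1+\frac1{4g}.
\end{equation}

Next, let $t$ be the least integer $n\ge2$ with $q_n\le\de$. The sequence $(q_n)$ is non-increasing, and $q_1=\frac12\ge\de$.
By \eqref{beta},
$$
t^2\de\le4\beta,\qquad\sum_{n\ge t}nq_n\le\beta .
$$
For $0<s\le1/t$, the interval $[1/s,2/s]$ contains at least $1/(2s)$ integers $n$, and each has
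$n(1-s/2)^n\ge1/(4s)$. As $q_n\to0$, there is no atom of $\nu$ at $0$. Therefore,
\begin{equation}\label{tail}
\int_{[0,1/t]}s^{-2}\,\nu(ds)\le8\beta .
\end{equation}
Let $X=(T-5tI)_+$. By (M3), $T\preceq5(\chi^{-1}I+L)^{-1}$, and so
$\|X\|_2\le5\sqrt{8\beta}$ by Lemma \ref{lem:trace} and \eqref{tail}. The operator $T-X$ has norm at most $5t$.

Let $S(x,y)=z^m\s_m(x,y)$. By \eqref{mg} and \eqref{hyp}, $((\De-1)z)^m\le e^{1/8}$, and hence
$$
\|S\|_1\le\tfrac32e^{1/8}\le2,\qquad\|S\|_2^2=z^m\|S\|_1\le3\de .
$$
Since $0\le H\le ST$ pointwise,
\begin{equation}\label{imp2}
\eta\le\|S(T-X)\|_2+\|SX\|_2\le5t\sqrt{3\de}+10\sqrt{8\beta}\le50\sqrt\beta<\eta_0 .
\end{equation}

We conclude that $\mathcal I=[0,\zc)$, which proves (M3). Let $z\uparrow\zc$. Then \eqref{three} gives (M1), and
\eqref{imp1}--\eqref{imp2} give the lower bound for $\mu$. The upper bound $\mu\le\De-1$ is elementary.
By \eqref{b1} and monotone convergence,
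\begin{equation}\label{crit}
\sum_\om|\om|\,\zc^{|\om|}|\ka_1(\om)|\le\tfrac1{100}.
\end{equation}

\smallskip\noindent\emph{Proof of {\rm(M2)}.}
Write $z=\zc w$, and let $\mathcal A$ be the Banach algebra of power series in $w$ whose coefficients are absolutely summable.
By \eqref{crit}, we have $(1+z)\ol{K_1}=\sum_nk_nw^n$ with $\sum_nn|k_n|\le\frac3{100}$. By \eqref{K0} and \eqref{inv},
$$
\frac{1+z}{\chi(z)}=1-(\De-1)\zc w-\sum_nk_nw^n .
$$
The right side vanishes at $w=1$, since $\chi(z)\to\oo$. It therefore equals $(1-w)R(w)$, where
$$
R(w)=(\De-1)\zc+\sum_nk_n(1+w+\dots+w^{n-1}).
$$
The first term is at least $1$, and the second has norm at most $\frac3{100}$, so that $R$ is invertible in $\mathcal A$.
Hence $(1-w)\chi(\zc w)\in\mathcal A$. The partial sums of the coefficients of this series are the numbers $\s_n\mu^{-n}$,
which therefore converge. Their limit is at least $1$ since $\s_n\ge\mu^n$.

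\smallskip\noindent\emph{Proof of {\rm(M4)}.}
Let $\pi$ be a $k$-step SAW from $o$ to $x$, and let $Z=\{\pi_0,\dots,\pi_{k-1}\}$. Let $\s_n^Z$, $\chi^Z$, and $T^Z(x,y)$ be
the analogues of $\s_n$, $\chi$, and $T(x,y)$ for SAWs from $x$ that avoid $Z$. Let $J(y)$ be the sum of $z^{|\om|}\ka(\om)$ over
walks from $y$ that meet $Z$. Separating the last factor in \eqref{exp}, we have
$\chi^Z=1+\sum_yT^Z(x,y)\bigl(\ol K-J(y)\bigr)$. By \eqref{inv},
$$
\chi^Z=\chi\cdot\Bigl(1-\sum_yT^Z(x,y)J(y)\Bigr).
$$
By (M1) and re-rooting, the last sum has norm in $\mathcal A$ at most
$$
3|Z|\sum_\om(|\om|+1)\,\zc^{|\om|}|\ka(\om)|,
$$
which is finite by \eqref{crit} and the fact that $\zc<1$.
Thus $(\s_n^Z\mu^{-n})$ is the convolution of a convergent sequence with an absolutely summable one, and it converges.
The $\PP_n$-probability of starting with $\pi$ is $\s_{n-k}^Z/\s_n$, and (M4) follows.
\end{proof}

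\begin{proof}[Proof of Theorem \ref{thm:1}]
In each of cases (a)--(c), let $G_0$ and $\theta$ be as in the corresponding case of Lemma \ref{lem:spec}.
The graph $G_0$ has dimension greater than four. By \eqref{growth} and that lemma, $\nu[0,s]\le C(\theta s)^{5/2}$, whence
$$
q_n\le\int e^{-ns/2}\,\nu(ds)=\frac n2\int_0^\oo e^{-ns/2}\,\nu[0,s]\,ds\le C(\theta/n)^{5/2}.
$$
On splitting the sum in \eqref{beta} at $n=\theta\de^{-2/5}$, we obtain $\beta\le C\theta^2\de^{1/5}$.

In case (a), take $g=\lceil C_0\rceil$. Since $\De\le(\De-1)^2$, we have $\beta\le C2^{4-m/5}$ once $m\ge20$.
In case (b), take $g=3$, so that $\beta\le C(\De-1)^{-1/5}$.
In case (c), take $g=3$ again. Then $\De-1=v_0(r)-2\ge\frac12cr^5$, so that $\beta\le C\De_0^2/r$.
In every case, $\beta\le\beta_0$ if $C_0$ is large enough, and Theorem \ref{thm:3} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
We have $v(r)\asymp r^d$ with $d\ge5$, and constants may now depend on $G$. We may assume that $\lambda\ge2$.
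Let $z=\zc e^{-1/n}$, and write $T=T_z$, $\chi=\chi(z)$. By (M2), $\chi\le Cn$. Furthermore, a given $j$-step SAW is the initial part of $\om$ with
probability at most $\s_{n-j}/\s_n\le Cz^j$. Hence,
\begin{equation}\label{occ}
\PP(\om_k\in Y)\le\frac Cn\sum_{y\in Y}T(o,y),\qquad Y\subseteq V .
\end{equation}

Let $r\ge1$, and let $f$ be the unit vector proportional to $\max\{r-d_G(o,\cdot),0\}$. Then
$\langle f,Lf\rangle\le4v(r+1)/(r^2v(r/2))\le Cr^{-2}$. If $d_G(o,y)\ge2r$, the functions $e_o$ and $e_y$ have disjoint supports,
and $\psi(o,y)=1$. By \eqref{form}, the Cauchy--Schwarz inequality, and (M3),
$$
\sum_{y:\,d_G(o,y)\ge2r}T(o,y)\le\chi-\langle f,Tf\rangle\le\chi-\frac1{\langle f,T^{-1}f\rangle}
\le5\chi^2\langle f,Lf\rangle\le\frac{Cn^2}{r^2}.
$$
With $2r=\lambda\sqrt n$, we obtain from \eqref{occ} that $\PP(d_G(o,\om_k)\ge\lambda\sqrt n)\le C\lambda^{-2}$.

For the other tail, let $r=\sqrt n/\lambda$. Since $\om_k\ne o$, we may assume that $r\ge1$. Let $u$ be the indicator function of $B(2r)$,
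and let $\nu_u$ be the spectral measure of $L$ associated with $u$. It has total mass $v(2r)$, and $\nu_u\le v(2r)^2\nu$ by the
triangle inequality. By Lemma \ref{lem:spec}(a), $\nu[0,s]\le Cs^{d/2}$. Using (M3), and splitting the integral below at $s=r^{-2}$, we find that
\begin{align*}
v(r)\sum_{y\in B(r)}T(o,y)\le\langle u,Tu\rangle&\le5\int s^{-1}\,\nu_u(ds)\\
&\le5r^2v(2r)+Cv(2r)^2r^{2-d}\le Cr^2v(r).
\end{align*}
By \eqref{occ}, $\PP(d_G(o,\om_k)\le r)\le Cr^2/n=C\lambda^{-2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBS}
R.~Bauerschmidt, D.~C. Brydges, and G.~Slade, \emph{Logarithmic correction for the susceptibility of the
4-dimensional weakly self-avoiding walk: a renormalisation group analysis}, Commun. Math. Phys. \textbf{337} (2015), 817--877.

\bibitem{BHK}
E.~Bolthausen, R.~van~der Hofstad, and G.~Kozma, \emph{Lace expansion for dummies},
Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{54} (2018), 141--153.

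\bibitem{BCHSS}
C.~Borgs, J.~T. Chayes, R.~van~der Hofstad, G.~Slade, and J.~Spencer, \emph{Random subgraphs of finite graphs II.
The lace expansion and the triangle condition}, Ann. Probab. \textbf{33} (2005), 1886--1944.

\bibitem{BS}
D.~C. Brydges and T.~Spencer, \emph{Self-avoiding walk in 5 or more dimensions},
Commun. Math. Phys. \textbf{97} (1985), 125--148.

\bibitem{Choi}
M.-D. Choi, \emph{A Schwarz inequality for positive linear maps on $C^*$-algebras},
Illinois J. Math. \textbf{18} (1974), 565--574.

\bibitem{DMPS}
H.~Duminil-Copin, A.~Markar, R.~Panis, and G.~Slade, \emph{A random walk approach to high-dimensional
critical phenomena}, (2026), \url{arXiv:2605.21438}.

\bibitem{FH}
R.~Fitzner and R.~van~der Hofstad, \emph{Generalized approach to the non-backtracking lace expansion},
Probab. Theory Related Fields \textbf{169} (2017), 1041--1119.

\bibitem{Grig}
G.~R. Grimmett, \emph{Connective constants of Grigorchuk graphs}, (2026), \url{arXiv:2608.19349}.

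\bibitem{GL}
G.~R. Grimmett and Z.~Li, \emph{Bounds on connective constants of regular graphs},
Combinatorica \textbf{35} (2015), 279--294.

\bibitem{Gro}
M.~Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES \textbf{53} (1981), 53--73.

\bibitem{jmh}
J.~M. Hammersley, \emph{Percolation processes II. The connective constant},
Proc. Camb. Phil. Soc. \textbf{53} (1957), 642--645.

\bibitem{HS}
T.~Hara and G.~Slade, \emph{Self-avoiding walk in five or more dimensions I. The critical behaviour},
Commun. Math. Phys. \textbf{147} (1992), 101--136.

\bibitem{Hut}
T.~Hutchcroft, \emph{Self-avoiding walk on nonunimodular transitive graphs},
Ann. Probab. \textbf{47} (2019), 2801--2829.

\bibitem{Law}
G.~F. Lawler, \emph{The infinite self-avoiding walk in high dimensions}, Ann. Probab. \textbf{17} (1989), 1367--1376.

\bibitem{LO}
R.~Lyons and S.~Oveis Gharan, \emph{Sharp bounds on random walk eigenvalues via spectral embedding},
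Int. Math. Res. Not. (2018), 7555--7605.

\bibitem{LP}
R.~Lyons and Y.~Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

\bibitem{ms}
N.~Madras and G.~Slade, \emph{The Self-Avoiding Walk}, Birkh\"auser, Boston, 1993.

\bibitem{MW}
N.~Madras and C.~C. Wu, \emph{Self-avoiding walks on hyperbolic graphs},
Combin. Probab. Comput. \textbf{14} (2005), 523--548.

\bibitem{NP}
A.~Nachmias and Y.~Peres, \emph{Non-amenable Cayley graphs of high girth have $p_c<p_u$ and mean-field exponents},
Electron. Commun. Probab. \textbf{17} (2012), no.~57.

\bibitem{Sl}
G.~Slade, \emph{The Lace Expansion and its Applications}, Lecture Notes in Math., vol.~1879, Springer, Berlin, 2006.

\bibitem{TT}
R.~Tessera and M.~C.~H. Tointon, \emph{A finitary structure theorem for vertex-transitive graphs of polynomial growth},
Combinatorica \textbf{41} (2021), 263--298.

\bibitem{Tro}
V.~I. Trofimov, \emph{Graphs with polynomial growth}, Math. USSR-Sb. \textbf{51} (1985), 405--417.

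\end{thebibliography}

\end{document}
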